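\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\upshape(\arabic*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
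\newcommand{\uu}{\mathfrak{u}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Fl}{\mathcal{F}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mdp}{mid}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Grass}{Grass}

\begin{document}

\title[Compact quotients and triviality of normal bundles]
{Compact quotients of homogeneous spaces and topological triviality of normal bundles}
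\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kassel, Morita, and Tholozan showed that when a reductive homogeneous space
$G/H$ has compact quotients, the normal sphere bundle of its maximal compact
subspace is fiber-homotopically trivial. We prove that the normal bundle is
moreover stably trivial as a topological bundle, and that the homotopy
trivialization comes from one sphere in the tangent space of $G/K$.
For symmetric $G/H$, we deduce that the normal bundle is trivial as a vector
bundle and that $G/H$ has local geometric fibrations, as they conjectured.
We also establish Kobayashi's conjecture on standard quotients for all
irreducible symmetric spaces outside two families with $G=\OO(p,q+1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem and main theorem}

Consider a connected reductive homogeneous space $G/H$. Thus $G$ is a real
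linear reductive Lie group, and $H$ is a reductive subgroup stable under a
Cartan involution $\theta$ of $G$. We say that $G/H$ \emph{admits compact
quotients} if some discrete subgroup $\Gamma$ of $G$ acts on it properly
discontinuously and cocompactly. Such a quotient is \emph{standard} if $\Gamma$
lies in a reductive subgroup of $G$ that acts properly on $G/H$. The problem of
deciding which spaces admit compact quotients goes back to Kobayashi
\cite{Kob89}. He conjectured that they are exactly the spaces admitting
standard ones \cite[Conj.\,4.3]{Kob01}.

Write $\g=\kk\oplus\p$ and $\h=\kk_H\oplus\p_H$ for the Cartan decompositions,
and set $K=G^\theta$, $K_H=K\cap H$, and $X=K/K_H$. For $x=kK_H\in X$, let
\[
E_x=\Ad(k)\p_H,\qquad N_x=E_x^\perp\subset\p,
\]
and let $\pr_x\colon\p\to N_x$ be the orthogonal projection. The spaces $N_x$
form the normal bundle $N$ of $X$ in $G/H$, whose rank we denote by $d$.
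The spaces $E_x$ form a vector bundle $E$ and sweep out the cone
$\Cone=\Ad(K)\p_H$.

Our starting point is the main theorem of Kassel--Morita--Tholozan
\cite[Th.\,1.3]{KMT26}: \emph{the existence of compact quotients forces the
sphere bundle $S(N)$ to be fiber-homotopically trivial}. Call a vector bundle
of rank $\ell$ over $X$ \emph{topologically trivial} if it is homeomorphic to
$X\times\R^\ell$ by a map commuting with the projections to $X$. Call it
\emph{stably} topologically trivial if this holds after adding a trivial vector
bundle. We prove the following.

\begin{thm}\label{thm:Main}
Let $G/H$ be a noncompact reductive homogeneous space admitting compact
quotients. Then:
\begin{enumerate}
\item the bundle $N$ is stably topologically trivial, and so all its rational
Pontryagin classes vanish;
\item there is a continuous map $\varphi\colon\Sph^{d-1}\to\p\smallsetminus\Cone$
such that
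\[
X\times\Sph^{d-1}\to S(N),\qquad
(x,u)\mapsto\frac{\pr_x\varphi(u)}{\|\pr_x\varphi(u)\|}
\]
is a fiber-homotopy equivalence.
\end{enumerate}
\end{thm}

Assertion~(2) contains the theorem of \cite{KMT26}. Neither assertion follows
from the fiber-homotopical triviality of $S(N)$. For~(1), there are spaces for
which $S(N)$ is fiber-homotopically trivial but $p_1(N)\neq0$
\cite[Prop.\,9.9]{KMT26}. For~(2), we shall exclude spaces for which $N$ is
trivial as a vector bundle.

\subsection{Applications to symmetric spaces}

A \emph{local geometric fibration} of $G/H$ is a smooth fibration of a nonempty
open subset of $G/H$ by $G$-translates of $X$. It is conjectured in
\cite[Conj.\,9.6]{KMT26} that compact quotients can exist only in the presence
of such a fibration. Theorem~\ref{thm:Main} lets us prove this for every
symmetric space, irreducible or not.

\begin{thm}\label{thm:Fibrations}
A reductive symmetric space that admits compact quotients admits local
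geometric fibrations. In particular, its normal bundle $N$ is trivial as a
vector bundle.
\end{thm}

The proof goes through a classification. Let $\nu(q)$ be the number of integers
in $[1,q]$ that are congruent to $0$, $1$, $2$, or $4$ modulo $8$.

\begin{thm}\label{thm:Classification}
Let $G/H$ be a reductive symmetric space admitting compact quotients. Let
$(\g_1,\h_1)$ be an irreducible factor of $(\g,\h)$ with $\g_1$ simple and
$\h_1$ noncompact. Then $(\g_1,\h_1)$ is isomorphic to a pair in the following
table, where $p,q\geq1$.
\begin{center}
\begin{tabular}{c|c|c|c}
& $\g_1$ & $\h_1$ & Conditions\\ \hline
\textup{(a)} & $\so(p,q+1)$ & $\so(p,q)$ & $2^{\nu(q)}$ divides $p$\\
\textup{(b)} & $\so(p,q+1)$ & $\so(p,1)\oplus\so(q)$ & $2^{\nu(q)}$ divides $p$\\
\textup{(c)} & $\su(2p,2)$ & $\uu(2p,1)$ or $\spp(p,1)$ & ---\\
\textup{(d)} & $\so(2p,2)$ & $\uu(p,1)$ & ---\\
\textup{(e)} & $\so(8,\C)$ & $\so(7,\C)$ or $\so(7,1)$ & ---
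\end{tabular}
\end{center}
\end{thm}

Standard compact quotients exist in cases (c)--(e), for Riemannian symmetric
spaces, and for group manifolds (see \cite{KY05}). We therefore obtain:

\begin{coro}
Kobayashi's conjecture holds for every irreducible symmetric space, classical
or exceptional, that is not locally isomorphic to a member of the families
\textup{(a)} and \textup{(b)}.
\end{coro}

\subsection{Some important special cases}

\subsubsection{A Calabi--Markus phenomenon for the associated space}

When $G/H$ is noncompact and $\rk_\R H=\rk_\R G$, there are no compact quotients
\cite{Kob89}. Theorem~\ref{thm:Main}~(2) yields a dual statement, in which the
rank condition bears on the associated symmetric subgroup (see
Section~\ref{ss:Symmetric}).

\begin{thm}\label{thm:DualCM}
Let $G/L$ be a reductive symmetric space whose associated subgroup satisfies
$\rk_\R L^a=\rk_\R G$. Let $H$ be any noncompact $\theta$-stable reductive
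subgroup of $L$. Then $G/H$ has no compact quotients.
\end{thm}

For $H=L$, many instances were known before, by several different methods
\cite{Kob92,Ben96,Mor15,Tho15,KMT26}. The following two were left open in
\cite[Rem.\,8.1 and 9.11]{KMT26}:
\begin{itemize}
\item $\Sp(8,\R)/\U(3,1)$, where $L^a=\Sp(6,\R)\times\Sp(2,\R)$;
\item $\SU(n,n)/\OO^\ast(2n)$ with $n\geq3$ odd, where $L^a=\Sp(2n,\R)$.
\end{itemize}
In both, the bundle $N$ is trivial. Among non-symmetric spaces, the theorem
excludes $\SL(n,\R)/H$ for every noncompact semisimple subgroup $H$ of
$\SO(p,n-p)$.

\subsubsection{Indefinite Grassmannians}

\begin{thm}\label{thm:Grassmannians}
Let $p,q,q'\geq1$.
\begin{enumerate}
\item If $q,q'\geq2$, then $\OO(p,q+q')/(\OO(p,q)\times\OO(q'))$ has no compact
quotients.
\item The space $\U(p,q+q')/(\U(p,q)\times\U(q'))$ has compact quotients
precisely when $q=q'=1$ and $p$ is even.
\item The space $\Sp(p,q+q')/(\Sp(p,q)\times\Sp(q'))$ has no compact quotients.
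\end{enumerate}
\end{thm}

The best previous result was a divisibility condition on $p$
\cite[Th.\,1.6]{KMT26}, which leaves infinitely many values of $p$ for each
$(q,q')$. The case $q'=1$ of (2) and~(3) is announced in
\cite[Rem.\,7.5]{KMT26}, by a method combining Pontryagin classes with Anosov
representations.

\subsubsection{Subgroups with a large centralizer}

\begin{thm}\label{thm:Centralizer}
Suppose that $\kk$ is simple, that $[\p_H,\p_H]\neq0$, and that some nonzero
element of $\kk$ commutes with $\p_H$. Then $G/H$ has no compact quotients.
This applies whenever $G$ is complex simple and $H$ is a noncompact semisimple
subgroup with non-discrete centralizer.
\end{thm}

\subsection{Motivation and related work}\label{ss:Motivation}

Kobayashi--Yoshino \cite{KY05} studied a linearization of the problem, for the
\emph{tangential homogeneous space} $(K\ltimes\p)/(K_H\ltimes\p_H)$.

\begin{fact}[{\cite[\S\,5.3]{KY05}, \cite[Prop.\,9.3]{KMT26}}]\label{fact:Linear}
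The following are equivalent:
\begin{enumerate}[label={\upshape(\roman*)}]
\item the tangential homogeneous space admits compact quotients;
\item some linear subspace $V$ of $\p$ is complementary to $E_x$ for all $x\in X$;
\item $G/H$ admits local geometric fibrations.
\end{enumerate}
\end{fact}

Given $V$ as in~(ii), the maps $\pr_x$ trivialize $N$, and the unit sphere of
$V$ avoids $\Cone$. Theorem~\ref{thm:Main} recovers topological forms of these
two consequences from a compact quotient of $G/H$ itself. The tangential
versions of Theorems \ref{thm:DualCM} (for $H=L$) and~\ref{thm:Grassmannians}
are known from work of Kobayashi--Yoshino and Tojo (see \cite{Toj21}). Our case
analysis follows the scheme of \cite{Toj21}: rank conditions first, then
characteristic classes. It also relies on the $J$-group computations of
\cite{KMT26}.

The sphere $\varphi$ comes from a variation on the argument of
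\cite[\S\,4]{KMT26}. The main new ingredients are a midpoint construction in
$G/K$, which proves Theorem~\ref{thm:Main}~(1), and a use of equivariant
cohomology, which proves Theorem~\ref{thm:DualCM}. The idea of using
nonpositive curvature to shrink a bounded homotopy equivalence, and then
approximating it by a homeomorphism, is borrowed from work on the Novikov
conjecture, notably Ferry--Weinberger \cite{FW91}.

We do not prove that $N$ is trivial as a vector bundle when $G/H$ is not
symmetric. We also do not decide which members of the families (a) and~(b)
admit compact quotients. In particular, $\mathbf{H}^{4,2}_\R$ remains open;
see Li \cite{Li26} for recent restrictions in that case.

\subsection{Structure of the paper}

Section~\ref{s:Reminders} fixes notation. Section~\ref{s:Criterion} gives a
criterion for topological triviality, which Section~\ref{s:ProofMain} uses to
prove Theorem~\ref{thm:Main}. Section~\ref{s:Pontryagin} deduces Theorems
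\ref{thm:Grassmannians} and~\ref{thm:Centralizer} from its first assertion, and
Section~\ref{s:Mod2} deduces Theorem~\ref{thm:DualCM} from the second. Theorems
\ref{thm:Classification} and~\ref{thm:Fibrations} are proved in Sections
\ref{s:Classification} and~\ref{s:Fibrations}.

\section{Reminders: reductive homogeneous spaces}\label{s:Reminders}

\subsection{The Riemannian symmetric space and its leaves}

Let $Y=G/K$, with base point $y_0$. It is a complete, simply connected manifold
of nonpositive curvature. Hence $\Exp\colon\p\to Y$, $v\mapsto\exp(v)y_0$, is a
diffeomorphism whose inverse $\Log$ is $1$-Lipschitz. Moreover, midpoints
satisfy
\begin{equation}\label{eqn:Convexity}
\dist(\mdp(a,w),\mdp(a',w))\leq\tfrac12\dist(a,a').
\end{equation}
Let $I_y$ be the geodesic symmetry at $y$. Then $y=\mdp(a,w)$ if and only if
$a=I_y(w)$. For $y=\Exp(v)$ we have $I_y=\exp(2v)\circ I_{y_0}$.

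The orbit $Y_H=Hy_0=\Exp(\p_H)$ is totally geodesic, hence convex. For
$z=gH\in G/H$, we call $Y_z=gY_H$ the \emph{leaf} of $z$. We regard $X$ as the
$K$-orbit of the base point $o$ in $G/H$, so that $Y_x=\Exp(E_x)$ for $x\in X$.
We set $e=\dim\p_H$ and $n=\dim\p=d+e$.

Let $K_0\subset\OO(\p)$ be the connected group generated by $\ad\kk$. Since $X$
is connected, the spaces $E_x$ are exactly the $K_0$-translates of $\p_H$.

\begin{rmk}\label{rmk:Stabilizer}
The stabilizer of $Y_H$ in $G$ is the reductive subgroup
$H'=N_K(\p_H)\exp(\p_H)$, in which $H$ is cocompact. Thus $G/H$ admits compact
quotients if and only if $G/H'$ does. The maximal compact subspace of $G/H'$ is
the orbit $\overline X=K_0\cdot\p_H$ in the Grassmannian of $\p$. Its normal
bundle $\overline N$ has fiber $P^\perp$ at $P\in\overline X$.
\end{rmk}

\subsection{Symmetric pairs}\label{ss:Symmetric}

Suppose that $\h$ is the fixed subalgebra of an involution $\sigma$ commuting
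with $\theta$. The \emph{associated} subalgebra is
$\h^a=\g^{\sigma\theta}=\kk_H\oplus N_o$. Passing from $\h$ to $\h^a$ keeps $X$
and exchanges $N$ with $E$. Note that $N\oplus E=X\times\p$.

The pair $(\g,\h)$ is a direct sum of an abelian pair, of pairs on which
$\sigma$ is trivial, and of \emph{irreducible factors}. In an irreducible
factor, either $\sigma$ acts nontrivially on a simple ideal, or it exchanges
two simple ideals.

\section{A sufficient condition for topological triviality}\label{s:Criterion}

\begin{defn}
Let $B$ be a metric space and $C>0$. A continuous map $F\colon A\to B$ is a
\emph{$C$-equivalence} if there are a continuous map $F'\colon B\to A$ and
homotopies $\id_B\simeq FF'$ and $\id_A\simeq F'F$ with the following property.
The tracks of the first homotopy, and the images under $F$ of the tracks of the
second, all have diameter at most $C$.
\end{defn}

We give $\Sph^\ell$ its round metric, and spaces of maps to $\Sph^\ell$ the
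uniform distance.

\begin{fact}[Chapman--Ferry \cite{CF79}]\label{fact:CF}
For $\ell\geq5$ and $\eta>0$, there is $\delta>0$ such that every
$\delta$-equivalence from a closed topological $\ell$-manifold to $\Sph^\ell$ is
at distance less than $\eta$ from a homeomorphism.
\end{fact}

\begin{fact}[\v{C}ernavski\u{\i} \cite{Cer69}, Edwards--Kirby \cite{EK71}]\label{fact:EK}
For every $\eta>0$, there is $\eta'>0$ such that the $\eta'$-ball about the
identity in $\operatorname{Homeo}(\Sph^\ell)$ is contractible inside the
$\eta$-ball.
\end{fact}

The uniform distance is invariant under precomposition by homeomorphisms. So
the same $\eta'$ works for balls with any center, in the space of
homeomorphisms from any topological sphere to $\Sph^\ell$.

\begin{lem}\label{lem:Criterion}
Let $\xi$ be a real vector bundle of rank $\ell\geq5$ over a closed smooth
manifold $X$. Suppose there are $C>0$ and a proper continuous map
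$F\colon\xi\to\R^\ell$ whose restriction $F_x$ to each fiber is a
$C$-equivalence. Then $\xi$ is topologically trivial.
\end{lem}

\begin{proof}
Let $m=\dim X$ and $\eta_m=1$. Using Fact~\ref{fact:EK}, choose successively
$\eta_{m-1},\dots,\eta_0>0$ so that $\eta_j\leq\eta_{j+1}/4$ and every ball of
radius $3\eta_j$ contracts inside the concentric ball of radius $\eta_{j+1}/2$.
Let $\delta$ be given by Fact~\ref{fact:CF} for $\eta_0$.

Stereographic projection gives a $2$-Lipschitz inclusion
$\R^\ell\subset\Sph^\ell=\R^\ell\cup\{\infty\}$. After multiplying $F$ by a
small positive constant, we may assume that $2C\leq\delta$. Being proper, $F$
extends continuously to the fiberwise one-point compactification
$\widehat\xi$. The homotopy inverse of $F_x$ and the two homotopies are proper
as well, because $F_x$ is proper and the tracks are uniformly bounded in
$\R^\ell$. They therefore extend too, and each
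$\widehat F_x\colon\widehat\xi_x\to\Sph^\ell$ is a $\delta$-equivalence.

Triangulate $X$ finely enough that, over each closed simplex, $\xi$ has a
trivialization in which the maps $\widehat F_x$ are pairwise at distance less
than $\eta_0$. By induction on $j$, we construct a continuous family of
homeomorphisms $g_x\colon\widehat\xi_x\to\Sph^\ell$ over the $j$-skeleton, with
$\dist(g_x,\widehat F_x)<\eta_j$.

For $j=0$, apply Fact~\ref{fact:CF} at each vertex. Now take a $(j+1)$-simplex
with a vertex $v$, and work in the chosen trivialization over it. On the
boundary of the simplex we have
\[
\dist(g_x,g_v)<\eta_j+2\eta_0\leq3\eta_j .
\]
So the family extends over the simplex within distance $\eta_{j+1}/2$ of $g_v$.
The extension satisfies
$\dist(g_x,\widehat F_x)<\eta_{j+1}/2+2\eta_0\leq\eta_{j+1}$, which completes
the induction.

Finally, $g_x(\infty)$ is at distance less than $1$ from $\infty$. Compose $g_x$
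with the rotation carrying $g_x(\infty)$ to $\infty$ along the minimizing
geodesic; this rotation depends continuously on $x$. We obtain a continuous
bijection $\widehat\xi\to X\times\Sph^\ell$ over $X$, which is a homeomorphism
by compactness. It preserves the sections at infinity, so it restricts to a
topological trivialization of $\xi$.
\end{proof}

\section{Topological triviality of the normal bundle}\label{s:ProofMain}

This section is devoted to Theorem~\ref{thm:Main}. Let $\Gamma$ act properly
discontinuously and cocompactly on $G/H$. It is finitely generated, so
Selberg's lemma allows us to take it torsion-free. Let $U_R$ denote the closed
$R$-neighborhood of $\Gamma y_0$ in $Y$.

\subsection{Preliminary lemmas}

The first lemma is essentially in \cite[\S\,3.2]{KT24} and
\cite[\S\,4.1]{KMT26}.

\begin{lem}\label{lem:Leaves}
\leavevmode
\begin{enumerate}
\item There are $R_0>0$ and a continuous map $s\colon G/H\to Y$ such that
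$s(z)\in Y_z\cap U_{R_0}$ for all $z$.
\item For each $R>0$, there is $D(R)>0$ such that $Y_z\cap U_R$ has diameter at
most $D(R)$ for all $z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bundle $\Gamma\backslash G/K_H\to\Gamma\backslash G/H$ has contractible
fibers, hence a section. Lift it to a $\Gamma$-equivariant section
$G/H\to G/K_H$, and let $s$ be its composite with $G/K_H\to Y$. Then
$s(z)\in Y_z$. By equivariance and cocompactness, the image of $s$ lies in some
$U_{R_0}$.

(2) Let $A$ be the image in $G/H$ of the compact set
$\{g\in G\mid\dist(gy_0,y_0)\leq R\}$. If $Y_z$ comes within distance $R$ of
both $\gamma y_0$ and $\gamma'y_0$, then $z\in\gamma A\cap\gamma'A$. By
properness, $\gamma^{-1}\gamma'$ then lies in a finite set that does not depend
on $z$. This bounds $\dist(\gamma y_0,\gamma'y_0)$.
\end{proof}

\begin{lem}\label{lem:Retraction}
There are a manifold $M\simeq\R^d$, a trivial fiber bundle $r\colon Y\to M$
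whose fibers are leaves, one of them $Y_H$, and a continuous section
$f\colon M\to Y$ of $r$ with values in $U_{R_0}$.
\end{lem}

\begin{proof}
Extend a maximal abelian subspace $\ab_H$ of $\p_H$ to a maximal abelian
subspace $\ab$ of $\p$. Order the restricted roots lexicographically, using a
basis of $\ab$ that starts with a basis of $\ab_H$. The solvable Iwasawa
subgroups $B\subset G$ and $B_H\subset H$ then satisfy $B_H\subset B$. They act
simply transitively on $Y$ and $Y_H$ respectively.

Since $B$ is simply connected and solvable and $B_H$ is closed and connected,
$M=B/B_H$ is diffeomorphic to $\R^d$ (see \cite{Mos54}). The map
$r(by_0)=bB_H$ is a fiber bundle over a contractible base, and its fiber over
$bB_H$ is the leaf $bY_H$. We may therefore take $f(bB_H)=s(bH)$.
\end{proof}

The map $f$ is proper, because $rf=\id_M$. For $R\geq R_0$ and $a\in U_R$, the
points $a$ and $f(r(a))$ lie in $U_R$ and on the same leaf. Hence
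\begin{equation}\label{eqn:Retraction}
\dist(a,f(r(a)))\leq D(R).
\end{equation}

The next lemma is the heart of the proof.

\begin{lem}\label{lem:Midpoint}
For $x\in X$, define
\[
F_x\colon M\times Y_x\to Y,\qquad F_x(m,w)=\mdp(f(m),w).
\]
There is $C>0$ such that every $F_x$ is a $C$-equivalence. Moreover, the map
$(x,m,w)\mapsto F_x(m,w)$ is proper.
\end{lem}

\begin{proof}
Let $y=\Exp(v)$. Since $I_{y_0}$ preserves $Y_x$, the set
$I_y(Y_x)=\exp(2v)Y_x$ is the leaf of $\exp(2v)x$. Consequently
\[
a_x(y)=s(\exp(2v)x)
\]
is a point of $I_y(Y_x)\cap U_{R_0}$, depending continuously on $(x,y)$.

For any $a\in I_y(Y_x)\cap U_R$ with $R\geq R_0$, the pair $(r(a),I_y(a))$
belongs to $M\times Y_x$. As $y=\mdp(a,I_y(a))$, the inequalities
\eqref{eqn:Convexity} and~\eqref{eqn:Retraction} give
\begin{equation}\label{eqn:Key}
\dist\bigl(F_x(r(a),I_y(a)),\,y\bigr)\leq D(R)/2 .
\end{equation}
Define $F'_x(y)=\bigl(r(a_x(y)),I_y(a_x(y))\bigr)$. By~\eqref{eqn:Key}, the
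geodesic homotopy from $\id_Y$ to $F_xF'_x$ has tracks of length at most
$D(R_0)/2$.

Now let $(m,w)\in M\times Y_x$ and $y=F_x(m,w)$. The points $f(m)=I_y(w)$ and
$a_x(y)$ both lie in $I_y(Y_x)\cap U_{R_0}$, so
\begin{equation}\label{eqn:Close}
\dist(f(m),a_x(y))\leq D(R_0).
\end{equation}
Let $(a_t)_{t\in[0,1]}$ be the geodesic from the first point to the second.
Leaves are convex, so it stays in $I_y(Y_x)\cap U_{R_1}$, where
$R_1=R_0+D(R_0)$. The paths
\[
t\mapsto(r(a_t),I_y(a_t))
\]
run from $(m,w)$ to $F'_xF_x(m,w)$ and depend continuously on $(m,w)$.
By~\eqref{eqn:Key}, the image of such a path under $F_x$ stays within distance
$D(R_1)/2$ of $y$. Thus we may take $C=\max\{D(R_0),D(R_1)\}$.

Finally, suppose that $y=F_x(m,w)$ ranges over a compact set. Since $X$ is
compact, $a_x(y)$ stays in a compact set. By~\eqref{eqn:Close}, so does $f(m)$,
and hence so do $m=r(f(m))$ and $w=I_y(f(m))$.
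\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}

(1) Identify $M$ with $\R^d$, and $Y_x$ with $E_x$ by $\Exp$. The spaces
$M\times Y_x\times\R^5$ become the fibers of the vector bundle
$\xi=E\oplus\underline{\R}^{d+5}$, which has rank $n+5$. Since $\Log$ is a
$1$-Lipschitz homeomorphism, Lemma~\ref{lem:Midpoint} shows that the maps
\[
(\Log\circ F_x)\times\id_{\R^5}\colon\xi_x\to\p\times\R^5
\]
satisfy the hypotheses of Lemma~\ref{lem:Criterion}. So $\xi$ is topologically
trivial. It follows that $N\oplus\underline{\R}^{n+5}$ is homeomorphic over $X$
to the trivial bundle
\[
N\oplus\xi=X\times(\p\times\R^{d+5}).
\]
Rational Pontryagin classes are stable invariants of topological
$\R^\ell$-bundles \cite{Nov65,KS77}, so those of $N$ vanish.

(2) Let $m_0=r(y_0)$. Over $M\smallsetminus\{m_0\}$, the map $f$ is a section
of a trivial bundle with contractible fibers and total space
$Y\smallsetminus Y_H$. Therefore each arrow in
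\[
M\smallsetminus\{m_0\}\xrightarrow{\ f\ }Y\smallsetminus Y_H
\xrightarrow{\ \Log\ }\p\smallsetminus\p_H
\xrightarrow{\ \pr_o\ }N_o\smallsetminus\{0\}
\]
is a homotopy equivalence.

Every leaf $Y_x$ with $x\in X$ contains $y_0$. By Lemma~\ref{lem:Leaves}~(2),
it meets $f(M)$ only within distance $D(R_0)$ of $y_0$. As $f$ is proper, we
can choose a sphere $\Sph^{d-1}\subset M\simeq\R^d$, centered at $m_0$, whose
image under $f$ misses all these leaves. Let $\varphi$ be the restriction of
$\Log\circ f$ to this sphere. Then $\varphi$ avoids $\Cone$, so the bundle map
in the statement is well defined. It is a homotopy equivalence on the fiber
over $o$, hence on every fiber because $X$ is connected. Dold's theorem
\cite[Th.\,6.3]{Dol63} shows that it is a fiber-homotopy equivalence. \qed

\begin{rmk}
Here is the picture behind Lemma~\ref{lem:Midpoint}. Suppose that $(f(m),w)$
and $(f(m'),w')$ have the same midpoint. The symmetry at that point carries
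$Y_x$ to a leaf containing both $f(m)$ and $f(m')$. These two points lie near
the orbit of $\Gamma$, so properness forces them to be close. Thus $F_x$ fails
to be injective only at a bounded scale, and rescaling $\p$ makes that scale as
small as we wish.
\end{rmk}

\section{Pontryagin classes and first applications}\label{s:Pontryagin}

All Pontryagin classes have real coefficients; in particular $p_1(E)=-p_1(N)$.
As in \cite[\S\,5.2]{KMT26}, we write $\widetilde J(\xi)$ for the class of a
vector bundle $\xi$ in the reduced $J$-group of its base. This class is additive
in $\xi$, and vanishes exactly when $S(\xi)$ is stably fiber-homotopically
trivial. It vanishes when $\xi$ is stably topologically trivial, as one sees by
compactifying the fibers.

\subsection{Indefinite Grassmannians}

Let $\K$ be $\R$, $\C$, or $\Ha$. For $a,b\geq1$, let $T$ be the tautological
bundle over the Grassmannian $\Grass_\K(a,b)$ of $b$-planes in $\K^{a+b}$.

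\begin{fact}[{\cite[Fact\,7.1 and Lem.\,7.2]{KMT26}}]\label{fact:Order}
Let $c=\max\{a,b\}$. The order of $\widetilde J(T)$ is finite and larger than
$c$. It is divisible by $2^{\nu(c)}$ when $\K=\R$, and it is even when $\K=\C$.
\end{fact}

\begin{lem}\label{lem:Taut}
We have $p_1(T)\neq0$, unless $\K=\R$ and $\min\{a,b\}=1$, or $\K=\C$ and
$a=b=1$.
\end{lem}

\begin{proof}
We may replace $T$ by its orthogonal complement, and restrict to a smaller
Grassmannian. This reduces us to $\Grass_\R(2,2)$, $\C\PP^2$, and $\Ha\PP^1$.
The oriented double cover of the first is a quadric surface in $\C\PP^3$. On
this quadric and on $\C\PP^2$, the bundle $T$ underlies $\mathcal O(-1)$, so
$p_1(T)=c_1^2\neq0$. On $\Ha\PP^1=\Sph^4$, the class $p_1(T)$ is twice an
integral generator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Grassmannians}]
Here $X=\Grass_\K(q,q')$ and $N=T^{\oplus p}$. If compact quotients exist,
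Theorem~\ref{thm:Main} gives $p\cdot p_1(T)=0$ and $p\cdot\widetilde J(T)=0$.
The non-existence statements now follow from Lemma~\ref{lem:Taut} and
Fact~\ref{fact:Order}. The existence statement in~(2) is
\cite[Prop.\,4.9]{Kob89}.
\end{proof}

\subsection{A Lie-theoretic criterion}

Define an invariant symmetric bilinear form on $\kk_H$ by
\[
Q(\zeta,\zeta')=-\Tr\bigl((\ad\zeta\circ\ad\zeta')|_{\p_H}\bigr).
\]
It is positive semidefinite, and its kernel is the centralizer of $\p_H$ in
$\kk_H$.

\begin{lem}\label{lem:Quadratic}
Suppose that $p_1(N)=0$.
\begin{enumerate}
\item If $\kk$ is semisimple, then $Q$ extends to an invariant symmetric
bilinear form on $\kk$.
\item If $\kk$ is simple and $[\p_H,\p_H]\neq0$, then no nonzero element of
$\kk_H$ commutes with $\p_H$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Passing to a finite cover of $X$, we may assume that $K$ and $K_H$ are
connected. The Chern--Weil homomorphism of $K\to K/K_H$ sends $Q$ to a nonzero
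scalar times $p_1(E)$, hence to $0$. By a theorem of H.~Cartan
\cite[\S\,10]{Car51}, its kernel is the ideal generated by the restrictions of
the $K$-invariant homogeneous polynomials of positive degree on $\kk$. None has
degree one, so $Q$ is itself such a restriction.

(2) Pick $u,v\in\p_H$ with $\zeta=[u,v]\neq0$. For an invariant form on $\g$
that is definite on $\kk$, we have
$\langle[\zeta,u],v\rangle=\langle\zeta,\zeta\rangle\neq0$. Hence $Q\neq0$. A
nonzero invariant form on the compact simple algebra $\kk$ is definite, so $Q$
has trivial kernel by~(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Centralizer}]
By Remark~\ref{rmk:Stabilizer}, we may replace $H$ with $H'$. Then $\kk_H$
contains the centralizer of $\p_H$ in $\kk$, and Lemma~\ref{lem:Quadratic}~(2)
gives $p_1(N)\neq0$. We conclude by Theorem~\ref{thm:Main}~(1).

If $G$ is complex simple, then $\kk$ is simple. The centralizer of $\h$ is then
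a $\theta$-stable complex subalgebra, so it meets $\kk$ nontrivially as soon as
it is nonzero.
\end{proof}

\section{Non-vanishing in mod \texorpdfstring{$2$}{2} cohomology}\label{s:Mod2}

In this section, cohomology has coefficients in $\F_2$, and we assume that
$e=\dim\p_H\geq1$. Let $Z=\Cone\cap S(\p)$. This is a compact semialgebraic set
containing the sphere $S(\p_H)$.

\subsection{Essential pairs}

\begin{defn}
The pair $(\g,\h)$ is \emph{essential} if the restriction map
\[
\widetilde H^{e-1}(Z)\to\widetilde H^{e-1}(S(\p_H))=\F_2
\]
is surjective.
\end{defn}

\begin{lem}\label{lem:Essential}
If $G/H$ admits compact quotients, then $(\g,\h)$ is essential.
\end{lem}

\begin{proof}
This is clear when $d=0$. Otherwise, take $\varphi$ as in
Theorem~\ref{thm:Main}~(2). Since $\varphi$ avoids the cone $\Cone$, the formula
$(1-t)z-t\varphi(u)$ defines a map from the join $Z*\Sph^{d-1}$ to
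$\p\smallsetminus\{0\}$.

Restrict this map to $S(\p_H)*\Sph^{d-1}$, and deform $\varphi$ linearly to
$\pr_o\varphi$. The map remains nonzero throughout. After normalization, it
becomes the join of $\id_{S(\p_H)}$ with a homotopy equivalence
$\Sph^{d-1}\to S(N_o)$. So the restriction map
\[
\widetilde H^{n-1}(Z*\Sph^{d-1})\to\widetilde H^{n-1}(S(\p_H)*\Sph^{d-1})
\]
is surjective. Joining with $\Sph^{d-1}$ is $d$-fold suspension, and the lemma
follows.
\end{proof}

\subsection{Lifting to equivariant cohomology}

Fix a maximal abelian subspace $\ab$ of $\p$, with restricted Weyl group $W$,
simple roots $\Pi$, and closed positive chamber $\ab^+$. For $v\in\ab^+$, let
$I(v)=\{\alpha\in\Pi\mid\alpha(v)>0\}$. The stabilizer of $v$ in $K_0$ depends
only on $I=I(v)$; call it $K_I$. The orbit of $v$ is the real flag manifold
$\Fl_I=K_0/K_I$, and there is a projection $\Fl_J\to\Fl_I$ whenever $I\subset J$.
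For $w\in W$, let $\Pi_w$ be the set of simple roots that $w$ makes negative.

The Bruhat cells of $\Fl_I$ are indexed by the elements $w$ with
$\Pi_w\subset I$. They form a CW structure whose boundary maps vanish modulo~$2$
\cite{DKV83,RS19}. The projection $\Fl_J\to\Fl_I$ maps the cell $w$
homeomorphically onto the cell $w$ if $\Pi_w\subset I$, and onto a cell of
smaller dimension otherwise. Taking the classes dual to the cells gives the
following.

\begin{fact}\label{fact:Bruhat}
There are homogeneous classes $c_w\in H^*(\Fl_{\Pi_w})$, for $w\in W$, such that
for every $I$ the pullbacks of the $c_w$ with $\Pi_w\subset I$ form a basis of
$H^*(\Fl_I)$. In particular, every $K_0$-orbit $O$ in $\p$ satisfies
$\dim H^*(O)=\#(O\cap\ab)$.
\end{fact}

For a space $A$ with an involution $\tau$, write
$A_\tau=\Sph^\infty\times_{\Z/2}A$ for the Borel construction.

\begin{fact}[{see \cite[Ch.\,VII, Th.\,1.6]{Bre72}}]\label{fact:Smith}
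Let $\tau$ be a smooth involution of a closed manifold $A$, with fixed set
$A^\tau$. If $\dim H^*(A^\tau)=\dim H^*(A)$, then $H^*(A_\tau)\to H^*(A)$ is
surjective.
\end{fact}

\begin{prop}\label{prop:Formal}
Let $\tau$ be an involution of $\g$ that commutes with $\theta$ and fixes $\ab$
pointwise. Then $\tau$ preserves $Z$, and $H^*(Z_\tau)\to H^*(Z)$ is surjective.
\end{prop}

The splitting used in the proof is modelled on Davis's computation of the
homology of spaces with a reflection group action \cite{Dav87}.

\begin{proof}
The involution $\tau$ normalizes $K_0$ and each $K_I$. It therefore preserves
every $K_0$-orbit in $\p$, and hence $Z$. It also acts on each $\Fl_I$,
compatibly with the projections.

We first treat a single orbit $O$. The subalgebra $\g^\tau$ is $\theta$-stable,
and $\ab$ is maximal abelian in $\p^\tau$. The set $O^\tau=O\cap\p^\tau$ is a
union of orbits of the connected group generated by $\kk^\tau$. Each of these
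meets the finite set $O\cap\ab$, so there are finitely many. Applying
Fact~\ref{fact:Bruhat} to $\g^\tau$ and to $\g$, we find
\[
\dim H^*(O^\tau)=\#(O\cap\ab)=\dim H^*(O).
\]
By Fact~\ref{fact:Smith}, each $c_w$ therefore lifts to a class
$\widetilde c_w\in H^*((\Fl_{\Pi_w})_\tau)$.

Now let $\Delta=Z\cap\ab^+=Z/K_0$, with projections $\pi\colon Z\to\Delta$ and
$\pi_\tau\colon Z_\tau\to\Delta$. For $w\in W$, consider the open subset
\[
\Delta_w=\{v\in\Delta\mid\Pi_w\subset I(v)\}.
\]
The formula $kv\mapsto kK_{\Pi_w}$ defines a continuous $\tau$-equivariant map
$\pi^{-1}(\Delta_w)\to\Fl_{\Pi_w}$. Pulling back $\widetilde c_w$ gives a
cohomology class on $\pi_\tau^{-1}(\Delta_w)$.

Let $\mathcal A_w$ be the constant sheaf $\F_2$ on $\Delta_w$, extended by zero
to $\Delta$. The classes just constructed define the first of two morphisms in
the derived category of sheaves on $\Delta$:
\[
\bigoplus_{w\in W}\mathcal A_w[-\deg c_w]\longrightarrow
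R\pi_{\tau*}\F_2\longrightarrow R\pi_*\F_2 .
\]
The second is induced by the inclusion $Z\subset Z_\tau$. Since $\pi$ is proper,
the stalk of $R\pi_*\F_2$ at $v$ has cohomology $H^*(\Fl_{I(v)})$. On this
stalk, the composite sends the generators of the summands with
$\Pi_w\subset I(v)$ to the pullbacks of the corresponding $c_w$. The other
summands have zero stalk at $v$. By Fact~\ref{fact:Bruhat}, the composite is an
isomorphism. Taking hypercohomology over $\Delta$ shows that
$H^*(Z_\tau)\to H^*(Z)$ is surjective.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:DualCM}}

The theorem follows from Lemma~\ref{lem:Essential} and part~(2) of the next
proposition.

\begin{prop}\label{prop:Inessential}
Suppose that $\p_H\neq0$. The pair $(\g,\h)$ is not essential in either of the
following cases:
\begin{enumerate}
\item $\p_H\neq\p$ and $\rk_\R\h=\rk_\R\g$;
\item $\h$ is contained in a $\theta$-stable symmetric subalgebra $\mathfrak l$
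with $\rk_\R\mathfrak l^a=\rk_\R\g$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Here $Z=S(\p)$ is a sphere of dimension greater than $e-1$.

(2) Let $\sigma$ be the involution defining $\mathfrak l$, and let
$\tau=\sigma\theta$. Then $\tau=-\id$ on $\p_H$. By the rank assumption, we can
choose $\ab$ inside $\mathfrak l^a=\g^\tau$. Proposition~\ref{prop:Formal} then
shows that the image of $H^{e-1}(Z)$ in $H^{e-1}(S(\p_H))$ lies in the image of
$H^{e-1}(S(\p_H)_\tau)$.

As $\tau$ is the antipodal map of $S(\p_H)$, the latter image is that of the
pullback $H^{e-1}(\R\PP^{e-1})\to H^{e-1}(\Sph^{e-1})$. This pullback is zero
for $e\geq2$, and its image consists of the constants for $e=1$. In both cases,
the image in reduced cohomology is zero.
\end{proof}

\section{Compact quotients of symmetric spaces}\label{s:Classification}

We now prove Theorem~\ref{thm:Classification}. Let $G/H$ and $(\g_1,\h_1)$ be as
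in its statement, and write $(\g,\h)=(\g_1,\h_1)\oplus(\g_2,\h_2)$. Objects
attached to the two summands carry the index $1$ or $2$.

\subsection{Passing to an irreducible factor}

We need one earlier obstruction, which we state in terms of relative Lie
algebra cohomology.

\begin{fact}[{Morita \cite[Th.\,1.3]{Mor15}, building on \cite{KO90}}]\label{fact:Morita}
If a reductive homogeneous space $G/H$ admits compact quotients, then
$H^*(\g,\h;\R)\to H^*(\g,\kk_H;\R)$ is injective.
\end{fact}

\begin{lem}\label{lem:Factor}
\leavevmode
\begin{enumerate}
\item Both $\h_1$ and $\h_1^a$ have real rank smaller than that of $\g_1$.
\item For every connected symmetric space with Lie algebras $(\g_1,\h_1)$ or
$(\g_1,\h_1^a)$, the normal bundle has $\widetilde J=0$ and $p_1=0$.
\item The map $H^*(\g_1,\h_1;\R)\to H^*(\g_1,\kk_{H,1};\R)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have inclusions
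\[
S(\p_H)=S(\p_{H,1})*S(\p_{H,2})\subset Z_1*S(\p_{H,2})\subset Z .
\]
The pair $(\g,\h)$ is essential by Lemma~\ref{lem:Essential}. Desuspending, we
see that $(\g_1,\h_1)$ is essential too. Now apply
Proposition~\ref{prop:Inessential}.

(2) By Remark~\ref{rmk:Stabilizer} and Theorem~\ref{thm:Main}~(1), the bundle
$\overline N$ over $\overline X$ is stably topologically trivial. For a space
with Lie algebras $(\g_1,\h_1)$, consider the map $X_1\to\overline X$ given by
$x\mapsto E_{1,x}\oplus\p_{H,2}$. It pulls $\overline N$ back to the sum of
$N_1$ and a trivial bundle. For $(\g_1,\h_1^a)$, the same argument applies to
the complement of the normal bundle in $X_1\times\p_1$, which suffices by
additivity.

(3) This follows from Fact~\ref{fact:Morita} and the K\"unneth formula.
\end{proof}

From now on we drop the index $1$, and use only the conclusions of
Lemma~\ref{lem:Factor}.

\subsection{The pairs satisfying the rank conditions}

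Consider the pairs in Berger's classification \cite{Ber57} (see also
\cite{OS84}) with $\g$ simple and $\h$ noncompact. Those satisfying
Lemma~\ref{lem:Factor}~(1) are found among the indefinite Grassmannians and the
pairs of the following table, up to exchanging $\h$ and $\h^a$. An empty last
column means that the pair is isomorphic to its associated pair. In rows 1, 2,
4, and~5 we take $p\geq q\geq1$.

\begin{center}
\begin{tabular}{c|c|c|c}
& $\g$ & $\h$ & $\h^a$\\ \hline
1 & $\so(p+q,\C)$ & $\so(p,\C)\oplus\so(q,\C)$ & $\so(p,q)$\\
2 & $\so^*(2p+2q)$ & $\so^*(2p)\oplus\so^*(2q)$ & $\uu(p,q)$\\
3 & $\sll(2p,\C)$, $p\geq2$ & $\spp(2p,\C)$ & $\sll(p,\Ha)$\\
4 & $\so(2p,2q)$ & $\uu(p,q)$ & \\
5 & $\su(2p,2q)$ & $\spp(p,q)$ & \\
6 & $\sll(2p,\R)$, $p\geq2$ & $\sll(p,\C)\oplus\so(2)$ & $\spp(2p,\R)$\\
7 & $\ee_{6(6)}$ & $\su^*(6)\oplus\su(2)$ & $\ff_{4(4)}$\\
8 & $\ee_{7(7)}$ & $\so^*(12)\oplus\su(2)$ & $\ee_{6(2)}\oplus\so(2)$\\
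9 & $\ee_{8(8)}$ & $\ee_{7(-5)}\oplus\su(2)$ & \\
10 & $\ee_{6(2)}$ & $\so^*(10)\oplus\so(2)$ & \\
11 & $\ee_{7(-5)}$ & $\ee_{6(-14)}\oplus\so(2)$ & \\
12 & $\ee_{6(-14)}$ & $\ff_{4(-20)}$ & \\
13 & $\ee_{6}(\C)$ & $\ff_4(\C)$ & $\ee_{6(-26)}$\\
14 & $\spp(4p,\R)$ & $\spp(2p,\C)$ &
\end{tabular}
\end{center}

For classical $\g$, the discarded pairs are tabulated in
\cite[Table~4]{Toj21}. For complex $\g$, the couples $\{\h,\h^a\}$ consist of a
real form $\g_0$ and the complexification of its maximal compact subalgebra.
One member has full real rank when $\g_0$ is split or has a compact Cartan
subalgebra, which leaves only rows 1, 3, and~13.

For the other exceptional $\g$, the noncompact subalgebras $\h$ of smaller real
rank that do not occur in rows 7--12 are listed below. In each case $\h^a$ has
full real rank.

\begin{center}\small
\begin{tabular}{c|c|c}
$\g$ & $\h$ & $\h^a$, respectively\\ \hline
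$\ee_{6(6)}$ & $\spp(2,2)$; \ $\spp(8,\R)$ &
 $\so(5,5)\oplus\R$; \ $\sll(6,\R)\oplus\sll(2,\R)$\\
$\ee_{6(2)}$ & $\su(4,2)\oplus\su(2)$; \ $\spp(3,1)$ &
 $\so(6,4)\oplus\so(2)$; \ $\ff_{4(4)}$\\
$\ee_{6(-26)}$ & $\ff_{4(-20)}$; \ $\spp(3,1)$ &
 $\so(9,1)\oplus\R$; \ $\su^*(6)\oplus\su(2)$\\
$\ee_{7(7)}$ & $\su(4,4)$; \ $\su^*(8)$ &
 $\so(6,6)\oplus\sll(2,\R)$; \ $\ee_{6(6)}\oplus\R$\\
$\ee_{7(-5)}$ & $\su(6,2)$ & $\ee_{6(2)}\oplus\so(2)$\\
$\ee_{7(-25)}$ & $\ee_{6(-14)}\oplus\so(2)$; \ $\su(6,2)$ &
 $\so(10,2)\oplus\sll(2,\R)$; \ $\so^*(12)\oplus\su(2)$\\
$\ee_{8(8)}$ & $\so^*(16)$ & $\ee_{7(7)}\oplus\sll(2,\R)$\\
$\ff_{4(4)}$ & $\spp(2,1)\oplus\spp(1)$ & $\so(5,4)$
\end{tabular}
\end{center}

\subsection{Proof of Theorem~\ref{thm:Classification}}

We go through the remaining cases. For irreducible spaces, several of them were
excluded earlier by other means \cite{Kob89,Kob92,Ben96,Mor15}. Here we need
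arguments that rest on Lemma~\ref{lem:Factor} alone.

\subsubsection{Indefinite Grassmannians}

Let $G$ be the isometry group of a Hermitian form of signature $(p+p',q+q')$
over $\K$. Let $H$ be the stabilizer of an orthogonal splitting into signatures
$(p,q)$ and $(p',q')$. Then $X=\Grass_\K(p,p')\times\Grass_\K(q,q')$.

On the second factor, $N$ restricts to $T^{\oplus p}\oplus(T^\perp)^{\oplus p'}$,
so Lemma~\ref{lem:Factor}~(2) gives
\begin{equation}\label{eqn:Grass}
(p-p')\,\widetilde J(T)=0,\qquad(p-p')\,p_1(T)=0 .
\end{equation}
The same equations hold on the first factor, with $q-q'$ in place of $p-p'$.

Suppose first that $p,p',q,q'\geq1$. By symmetry, we may assume that
$\max\{p,p'\}\geq\max\{q,q'\}$. Then $|q-q'|<\max\{p,p'\}$, so
Fact~\ref{fact:Order}, applied to the first factor, forces $q=q'$. If $p=p'$ or
$q=1$, then
\[
\rk_\R H=\min\{p,q\}+\min\{p',q\}=\rk_\R G,
\]
contrary to Lemma~\ref{lem:Factor}~(1). Otherwise, \eqref{eqn:Grass}
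contradicts Lemma~\ref{lem:Taut}.

We may thus assume that $p'=0$. Then $p,q,q'\geq1$, since $\h$ is noncompact
and different from $\g$. By \eqref{eqn:Grass}, Lemma~\ref{lem:Taut}, and
Fact~\ref{fact:Order}, we are in case (a) or~(b), or in case~(c) with
$\h=\uu(2k,1)$ for some $k\geq1$.

\subsubsection{Rows 1--5}

The proof of \cite[Th.\,1.4]{KMT26}, in Section~8 of that paper, shows that
$\widetilde J(N)\neq0$ for a suitable space with the given Lie algebras. For
simple $\g$, the only exceptions are:
\begin{itemize}
\item row 1 with $(p,q)=(7,1)$, which is case~(e);
\item row 2 with $(p,q)=(3,1)$, where both pairs are isomorphic to
$(\so(6,2),\uu(3,1))$ and fall under case~(d);
\item rows 4 and 5 with $q=1$, which fall under cases (d) and~(c).
\end{itemize}

\subsubsection{Rows 6--9}

Row 6 with $p=2$ consists of indefinite Grassmannians of $\so(3,3)$, which we
have already treated. In the other cases, $\kk$ is $\so(2p)$ with $p\geq3$,
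$\spp(4)$, $\su(8)$, or $\so(16)$, and is therefore simple. The listed
subalgebra $\h$ has a noncompact simple ideal and a nonzero compact ideal.
Hence $p_1(N)\neq0$ by Lemma~\ref{lem:Quadratic}~(2).

\subsubsection{Rows 10 and 11}

Here $\kk=\kk'\oplus\su(2)$, where $\kk'$ is $\su(6)$ or $\so(12)$. The algebra
$\kk_H$ is $\su(5)\oplus\R^2$ or $\so(10)\oplus\R^2$ respectively, and has the
same rank as $\kk$. As a representation of $\su(2)$, the space $\p\otimes\C$ is
a sum of copies of $\C^2$.

Suppose that $p_1(N)=0$. By Lemma~\ref{lem:Quadratic}~(1), the form $Q$ is the
restriction of $aB'+bB''$, where $B'$ and $B''$ are the Killing forms of $\kk'$
and $\su(2)$. The semisimple part of $\kk_H$ lies in $\kk'$ and acts
nontrivially on $\p_H$, so $a\neq0$.

Let $\zeta=\zeta'+\zeta''\in\kk'\oplus\su(2)$ span the center of $\h$. A maximal
torus of $\kk_H$ contains $\zeta$ and is also maximal in $\kk$, so it contains
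$\zeta'$. As $\zeta$ acts trivially on $\p_H$, we get
\[
0=Q(\zeta,\zeta')=aB'(\zeta',\zeta').
\]
Thus $\zeta$ is a nonzero element of $\su(2)$. Such an element acts invertibly
on $\p$, which contradicts $[\zeta,\p_H]=0$.

\subsubsection{Rows 12 and 13}

In row 12, we have $\kk=\so(10)\oplus\so(2)$ and $\kk_H=\so(9)$, and $N_o$ is
the spinor representation $\R^{16}$. In row 13, $\kk$ and $\kk_H$ are the
compact forms of $\ee_6$ and $\ff_4$. There $N_o=\R^{26}$ restricts to
$\R\oplus\R^9\oplus\R^{16}$ under $\so(9)\subset\ff_4$.

In both rows, the inclusion $(\so(10),\so(9))\subset(\kk,\kk_H)$ gives a map
$\Sph^9=\Spin(10)/\Spin(9)\to X$. The representation $\R\oplus\R^9$ extends to
$\Spin(10)$, so it induces a trivial bundle. The pullback of $N$ is therefore
stably isomorphic to $\Spin(10)\times_{\Spin(9)}\R^{16}$. This bundle represents
the nonzero element of $\widetilde J(\Sph^9)=\Z/2$ (see
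\cite[\S\,8.5.1 and App.\,A]{KMT26}). Hence $\widetilde J(N)\neq0$.

\subsubsection{Row 14}

The map of Lemma~\ref{lem:Factor}~(3) is the pullback in real cohomology along
\[
\Sp(2p)/\operatorname{Diag}(\Sp(p))\to
\Sp(2p)/(\Sp(p)\times\Sp(p))=\Grass_\Ha(p,p).
\]
The pullbacks of $T$ and $T^\perp$ are isomorphic, and their sum is trivial. So
$p_1(T)$ pulls back to zero, although it is nonzero by Lemma~\ref{lem:Taut}.
This contradicts Lemma~\ref{lem:Factor}~(3), and completes the proof of
Theorem~\ref{thm:Classification}. \qed

\section{Local geometric fibrations}\label{s:Fibrations}

\begin{proof}[Proof of Theorem~\ref{thm:Fibrations}]
By Fact~\ref{fact:Linear}, we must find a subspace $V$ of $\p$ complementary to
every $K_0$-translate of $\p_H$. This condition is preserved by direct sums of
pairs, so we may treat each summand of $(\g,\h)$ separately.

If the summand is abelian, or if $\p_H$ is $0$ or $\p$, any complement of $\p_H$
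will do. Suppose that $\sigma$ exchanges two simple ideals, so that
$\p=\p'\oplus\p''$. Then each $E_x$ is the graph of an isomorphism
$\p'\to\p''$, and we take $V=\p'$. The remaining summands are listed in
Theorem~\ref{thm:Classification}.

In cases (c)--(e), standard compact quotients exist. These provide geometric
fibrations \cite[Rem.\,9.7]{KMT26}, hence a subspace $V$.

In case~(a), we recall the construction of \cite[\S\,5.5]{KY05}. We have
$\p=\Hom(\R^{q+1},\R^p)$, and $E_x$ consists of the maps vanishing on the line
$x\in\R\PP^q$. Since $2^{\nu(q)}$ divides $p$, the Hurwitz--Radon theorem gives
a bilinear map $\beta\colon\R^p\times\R^{q+1}\to\R^p$ with
$\|\beta(v,u)\|=\|v\|\,\|u\|$. The space $V=\{\beta(v,\cdot)\mid v\in\R^p\}$ has
dimension $p$, and its nonzero elements are injective. It is therefore
complementary to every $E_x$.

Case~(b) is associated to case~(a), so its spaces $E_x$ are the orthogonal
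complements of the previous ones. We can then take $V^\perp$.

Finally, given $V$ for the whole pair $(\g,\h)$, the map
$(x,v)\mapsto\pr_x(v)$ is an isomorphism of vector bundles $X\times V\to N$.
\end{proof}

\end{document}
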